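\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{Th}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{obs}{Remark}[section]
\numberwithin{equation}{section}
\def\rr{\mathbb{R}}
\def\eps{\varepsilon}
\def\n{\nabla}
\def\one{\mathbf{1}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\dv}{div}

\title[Stability of planar Fermi gases]{New stability estimates for planar Fermi gases with point interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ground state energy
$$E(N_1,\ldots,N_q):=\inf_{\|\Psi\|=1}\la\Psi,H\Psi\ra$$
of $q$ species of fermions in the plane, with $N_\sigma$ particles of species $\sigma$. Here $H$ is the Hamiltonian with attractive two-body point interactions.

We prove stability of the second kind, for any number of species and arbitrary masses, in the form $E\geq -C(\sum_\sigma N_\sigma-\max_\sigma N_\sigma)$. In particular, the energy of the Fermi polaron is bounded below uniformly in the number of fermions for every mass ratio (Griesemer and Linden obtained this for ratios above $1.225$). The estimate includes a Lieb--Thirring term and a Hardy term, and it holds uniformly for potentials of small positive range.

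We also determine the first correction to the free Fermi energy at high density. The proofs extend to moving poles the geometric mean construction used by Cazacu for multipolar Hardy inequalities.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the many-particle Schr\"odinger operator
\begin{equation}\label{Heps}
H_\eps:=-\sum_{i=1}^N\kappa_i\Delta_i-\sum_{1\leq i<j\leq N}(\kappa_i+\kappa_j)\,v_{ij}(x_i-x_j),\qquad x_i\in\rr^2,
\end{equation}
and its limit as the range $\eps$ of the potentials tends to zero. Particle $i$ belongs to a species $\sigma(i)\in\{1,\ldots,q\}$, where $q\geq2$. Species $\sigma$ consists of $N_\sigma$ particles of mass $m_\sigma$. We put $\kappa_\sigma=1/(2m_\sigma)$, $\kappa_i=\kappa_{\sigma(i)}$ and $v_{ij}=v_{\sigma(i)\sigma(j)}$. The potentials $v_{\sigma\tau}=v_{\tau\sigma}$ are radial, with $v_{\sigma\sigma}=0$ and $0\leq v_{\sigma\tau}\leq\eps^{-2}\one_{\{|x|<\eps\}}$. Throughout, wave functions are antisymmetric in the variables of each species.

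For such a potential $v$, the radial solution of
\begin{equation}\label{zero}
-\Delta f=vf,\qquad f(0)=1,
\end{equation}
is positive for $|x|\leq\eps$, by Sturm comparison. If $v\neq0$, it is a multiple of $\log(a_v/|x|)$ for $|x|\geq\eps$. The number $a_v>\eps$ is the \emph{scattering length} of $v$. For $v=0$ we have $f=1$ and set $a_v=\infty$.

Point interactions are obtained as follows. Fix $a_{\sigma\tau}=a_{\tau\sigma}\in(0,\infty)$ for $\sigma\neq\tau$, and let
\begin{equation}\label{wells}
v_{\sigma\tau}=g_{\sigma\tau}(\eps)\,\eps^{-2}\one_{\{|x|<\eps\}},\qquad \frac{2}{g_{\sigma\tau}(\eps)}=\log\frac{a_{\sigma\tau}}{\eps}+\frac14+o(1),
\end{equation}
where the term $o(1)$ is chosen so that the scattering length is exactly $a_{\sigma\tau}$. Griesemer and Hofacker \cite{GH} proved that, for fixed $N$ and arbitrary masses, $H_\eps$ then converges in the norm resolvent sense to a self-adjoint operator $H$ as $\eps\to0$. This is the standard Hamiltonian with point interactions, constructed by Dell'Antonio, Figari and Teta \cite{DFT} (see also \cite{DR}). Two particles of species $\sigma\neq\tau$ form a bound state with binding energy $B_{\sigma\tau}=4e^{-2\gamma_E}(\kappa_\sigma+\kappa_\tau)a_{\sigma\tau}^{-2}$, where $\gamma_E$ is Euler's constant.

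Our main purpose is to estimate
\begin{equation}\label{E}
E(N_1,\ldots,N_q):=\inf\operatorname{spec}H .
\end{equation}
The system is \emph{stable of the second kind} if $E\geq-CN$. Such a bound is a prerequisite for thermodynamics. The basic case, $q=2$ with equal masses, is the usual model of the two-dimensional BCS--BEC crossover (see, e.g., \cite{BG}).

It is known from \cite{DFT} that $E$ is finite for each $N$. For equal masses, the general bound obtained in this way has the form $-e^{CN^2}$ (cf.\ \cite{GQT}). For bosons, Frank and Seiringer \cite{FS26} recently showed that the energy behaves like $-e^{CN}$, with an explicit $C$ (see also \cite{LW}). A linear bound must therefore come from the Pauli principle.

The closest result is due to Griesemer and Linden \cite{GL}. It concerns the \emph{Fermi polaron}, that is, $q=2$ and $N_2=1$. They proved that
\begin{equation}\label{GLbound}
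\inf_{N_1}E(N_1,1)>-\infty\qquad\text{if } m_2/m_1>1.225 .
\end{equation}
To our knowledge, \eqref{GLbound} has remained open for lighter impurities, including equal masses, and stability of the second kind has remained open when two or more species are large. In dimension three, Moser and Seiringer proved stability of the $N+1$ and $2+2$ systems under conditions on the masses \cite{MS1,MS2}. Frank and Seiringer \cite{FS12} obtained a Lieb--Thirring inequality for a different three-dimensional model, whose energy is nonnegative by construction.

If all particles but one are frozen, \eqref{Heps} becomes a multipolar Schr\"odinger operator. Cazacu and Zuazua \cite{CZ} and Cazacu \cite{C} obtained optimal multipolar Hardy inequalities by using as a weight the geometric mean of positive solutions attached to the individual poles. We follow that idea, but let the exponents of the mean depend on the configuration, so that each particle sees only boundedly many poles.

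\subsection*{Notation}
We write $X=(x_1,\ldots,x_N)$, $p_i=-\mathrm{i}\n_i$ and
$$N_*:=N-\max_\sigma N_\sigma,\qquad a:=\min_{\sigma\neq\tau}a_{\sigma\tau}.$$
The distance from $x_i$ to its $k$-th nearest neighbor, of any species, is $d_{i,k}$. We set $d_{i,k}=\infty$ if $N\leq k$. For a normalized $\Psi$, we denote by $\rho_\Psi$ the total one-particle density, so that $\int\rho_\Psi=N$, and we abbreviate $\la B\ra=\la\Psi,B\Psi\ra$. If $Q$ is a square, $tQ$ is the concentric square dilated by the factor $t$, and $n(Q)$ is the number of particles of $X$ in $Q$.

The cut-off $\chi$ equals $1$ on $[0,1/2]$, equals $2-2t$ for $t\in[1/2,1]$, and vanishes on $[1,\infty)$. The positive constants $c$ and $C$ depend only on $q$ and the masses.

\medskip
\noindent{\bf Main results.} Our first theorem answers both stability questions.

\begin{Th}\label{t1}
Let $q\geq2$ and $m_1,\ldots,m_q>0$. For all $N_1,\ldots,N_q$ and every normalized $\Psi$ in the form domain of $H$,
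\begin{equation}\label{main}
\la\Psi,H\Psi\ra\geq c\int_{\rr^2}\rho_\Psi^2+c\sum_{i=1}^N\int_{\rr^{2N}}\frac{|\Psi|^2}{d_{i,2}^2}-C\,\frac{N_*}{a^2}.
\end{equation}
In particular, $E(N_1,\ldots,N_q)\geq-Ca^{-2}N_*$.
\end{Th}

\begin{obs}
For two species we obtain
$$E(N_1,N_2)\geq-CB_{12}\min\{N_1,N_2\}.$$
This is the correct order, since widely separated pairs give $E\leq-B_{12}\min\{N_1,N_2\}$. The choice $N_2=1$ yields \eqref{GLbound} for every mass ratio.
\end{obs}

Theorem \ref{t1} follows from an estimate that is uniform in both the range and the number of particles.

\begin{Th}\label{t2}
There is $\gamma_0>0$, depending only on $q$ and the masses, with the following property. Assume that $0\leq v_{\sigma\tau}\leq\gamma_0\eps^{-2}\one_{\{|x|<\eps\}}$ and that all scattering lengths are at least $a$, where $2e^{1/\gamma_0}\eps\leq a<\infty$. Then \eqref{main} holds with $H_\eps$ in place of $H$, for every normalized $\Psi\in H^1(\rr^{2N})$.
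\end{Th}

The same weights give sharp information at high density. For $\Omega\subset\rr^2$ open and of finite area, let $E_\Omega$ be the infimum of $\la\Psi,H\Psi\ra$ over normalized functions in the form domain that vanish outside $\Omega^N$. Given densities $\rho_1,\ldots,\rho_q$ with sum $\rho>a^{-2}$, put
\begin{equation}\label{eos}
e(\rho_1,\ldots,\rho_q):=2\pi\sum_\sigma\kappa_\sigma\rho_\sigma^2-\frac{4\pi}{\log(\rho a^2)}\sum_{\sigma<\tau}(\kappa_\sigma+\kappa_\tau)\rho_\sigma\rho_\tau .
\end{equation}

\begin{Th}\label{t3}
Fix the masses and the scattering lengths. For every $\delta>0$ there is $\rho_0$ such that the following holds whenever $\rho\geq\rho_0$.
\begin{enumerate}[(i).]
\item For any $\Omega$, if $\rho_\sigma=N_\sigma/|\Omega|$, then
$$\frac{E_\Omega}{|\Omega|}\geq e(\rho_1,\ldots,\rho_q)-\frac{\delta\rho^2}{\log(\rho a^2)}.$$
\item Along any sequence of squares with $|\Omega|\to\infty$ and $N_\sigma/|\Omega|\to\rho_\sigma$,
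$$\limsup\frac{E_\Omega}{|\Omega|}\leq e(\rho_1,\ldots,\rho_q)+\frac{\delta\rho^2}{\log(\rho a^2)}.$$
\end{enumerate}
\end{Th}

\begin{obs}
Formula \eqref{eos} is the first-order equation of state used in the physics literature \cite{Bl,BG}. Its counterpart for dilute gases with \emph{repulsive} potentials was proved by Lieb, Seiringer and Solovej \cite{LSS}. With attraction, the additional difficulty is to exclude collapse on small scales.
\end{obs}

In Section \ref{general} we state the integral identity on which the paper rests. In Section \ref{stability} we apply it twice, to the collisions of two and of three particles, and deduce Theorems \ref{t1} and \ref{t2}. Theorem \ref{t3} is proved in Section \ref{high}. Section \ref{comments} lists some questions that we leave open.

\section{A general approach: geometric means with variable exponents}\label{general}

Let $A$ be a real, locally Lipschitz vector field on an open subset of $\rr^2$, and let $u$ be smooth with compact support in that set. Integration by parts gives
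\begin{equation}\label{square}
\int|\n u|^2=\int|\n u+Au|^2+\int\big(\dv A-|A|^2\big)|u|^2 .
\end{equation}
Let $\theta_0,\ldots,\theta_n\geq0$ be locally Lipschitz functions with sum $1$. Let $\phi_0=1$, and for $\alpha\geq1$ let $\phi_\alpha$ be positive and locally $C^{1,1}$ near the support of $\theta_\alpha$. We choose
\begin{equation}\label{field}
A=\sum_\alpha\theta_\alpha b_\alpha,\qquad b_\alpha:=-\frac{\n\phi_\alpha}{\phi_\alpha}.
\end{equation}
Since $\dv b_\alpha=-\Delta\phi_\alpha/\phi_\alpha+|b_\alpha|^2$, we have almost everywhere
\begin{equation}\label{mean}
\dv A-|A|^2=-\sum_\alpha\theta_\alpha\frac{\Delta\phi_\alpha}{\phi_\alpha}+\sum_{\alpha<\beta}\theta_\alpha\theta_\beta|b_\alpha-b_\beta|^2+\sum_\alpha\n\theta_\alpha\cdot b_\alpha .
\end{equation}

For $\theta_0=0$ and $\theta_\alpha=1/n$, the field is $-\n\log(\phi_1\cdots\phi_n)^{1/n}$, and \eqref{mean} is the identity of \cite{CZ} and \cite[Section 2]{C}. For an earlier use of partitions of unity in multipolar inequalities, see \cite{BDE}.

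In our first application, the first sum in \eqref{mean} cancels the pair potentials. In the second, the first sum vanishes after summation over the particles, and the second sum produces a Hardy weight.

\section{Stability: proofs of Theorems \ref{t1}--\ref{t2}}\label{stability}

In this section $\gamma$ and $\ell$ are positive numbers such that
\begin{equation}\label{hyp}
\gamma\leq\gamma_0,\qquad 2\eps\leq\ell,\qquad 0\leq v_{\sigma\tau}\leq\gamma\eps^{-2}\one_{\{|x|<\eps\}},\qquad a_{v_{\sigma\tau}}\geq\ell e^{1/\gamma}.
\end{equation}
The constant $\gamma_0\leq1/12$ will be decreased finitely many times. For $f$ as in \eqref{zero}, the function $t(r)=-rf'(r)/f(r)$ satisfies $t(0)=0$, $rt'=t^2+r^2v\geq0$ and $t(\ell)=1/\log(a_v/\ell)$. Hence
\begin{equation}\label{tsmall}
0\leq t(r)\leq\gamma,\qquad 0\leq r\leq\ell .
\end{equation}

\subsection{Preliminary weights: one particle and fixed poles}
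Let $y_1,\ldots,y_n\in\rr^2$ be distinct poles carrying potentials $v_1,\ldots,v_n$ as in \eqref{hyp}, with associated functions $f_j$ and $t_j$. Let $d_1(x)\leq d_2(x)$ be the distances from $x$ to the two nearest poles. In \eqref{field} we take
\begin{equation}\label{choice}
\phi_j(x)=f_j(|x-y_j|),\qquad\theta_j(x)=\chi\Big(\frac{|x-y_j|}{\ell}\Big)\chi\Big(\frac{|x-y_j|}{d_2(x)}\Big),\qquad 1\leq j\leq n.
\end{equation}
The exponent $\theta_j(x)$ vanishes unless $y_j$ is the unique nearest pole. Thus $\theta_0:=1-\sum_{j\geq1}\theta_j\geq0$, and $|A|\leq\gamma/d_1$ by \eqref{tsmall}. We put
$$D:=\n+A,\qquad U_\ell(x):=\frac{2}{\ell|x|}\one_{\{\ell/2<|x|<\ell\}}.$$
Note that $\int U_\ell=2\pi$ and $U_\ell\leq4\ell^{-2}$.

\begin{lema}\label{l1}
Let $W(x)=U_\ell(x-y_j)$ if the pole $y_j$ nearest to $x$ has $v_j\neq0$, and $W(x)=0$ otherwise. Let $n_\eps(x)$ be the number of poles at distance less than $\eps$ from $x$. Then, almost everywhere,
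$$\sum_jv_j(x-y_j)-\big(\dv A-|A|^2\big)\leq\gamma W+\frac{8\gamma}{d_2^2}\one_{\{d_2\leq2\ell\}}+\frac{\gamma n_\eps}{\eps^2}\one_{\{d_2<2\eps\}}.$$
\end{lema}

\begin{proof}
By \eqref{mean}, the left side is at most
$$\sum_{j\geq1}(1-\theta_j)v_j(x-y_j)+\sum_{j\geq1}|\n\theta_j||b_j|.$$
If $d_2\geq2\eps$ and $|x-y_j|<\eps$, then $\theta_j=1$. So the first sum vanishes unless $d_2<2\eps$, and it never exceeds $\gamma\eps^{-2}n_\eps$.

In the second sum only the nearest pole contributes. The derivative of the first factor of $\theta_j$ gives at most $\gamma W$. The derivative of the second factor is bounded by $4/d_2$. It contributes only where $d_2/2\leq d_1\leq\ell$, and there $|b_j|\leq2\gamma/d_2$.
\end{proof}

The next lemma shows that $D$ can replace $\n$ in the Sobolev and Poincar\'e inequalities, whatever the number and position of the poles.

\begin{lema}\label{l2}
Let $Q$ be a square of side $L$, and let $P_Q$ be the orthogonal projection onto the constants in $L^2(Q)$. For $u\in C_0^\infty(\rr^2\setminus\{y_1,\ldots,y_n\})$ put
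$$\mathcal E_Q:=\int_Q|Du|^2+\big(d_2^{-2}+L^{-2}\big)|u|^2.$$
Then, for all $\varphi\in H^1(Q;\mathbb C^2)$,
\begin{align}
\|u\|_{L^4(Q)}^2&\leq CL\,\mathcal E_Q,\label{sob}\\
\int_Q|A||u||\varphi|&\leq C\gamma\,\mathcal E_Q^{1/2}\Big(\int_Q|\varphi|^2+L^2|\n\varphi|^2\Big)^{1/2},\label{dual}\\
\frac12\int_Q|u|^2-\int_Q|P_Qu|^2&\leq CL^2\int_Q|Du|^2+\gamma^2d_2^{-2}|u|^2.\label{poinc}
\end{align}
\end{lema}

\begin{proof}
Starting from $Q$, divide a square $Q'$ into four equal squares whenever $3Q'$ contains at least two poles. The process stops, because the poles are distinct. Let $Q'$ be a final square, of side $L'$. On $Q'$ we have $d_2\geq L'$, and also $d_2\leq9L'$ unless $Q'=Q$. Hence the numbers
$$\mathcal F_{Q'}:=\int_{Q'}|Du|^2+(L')^{-2}|u|^2$$
have sum at most $C\mathcal E_Q$.

If $3Q'$ contains no pole, put $g=1$. If it contains the pole $y_j$, put
$$g(x)=\exp\int_{|x-y_j|}^{3L'}\chi(r/\ell)\,t_j(r)\,\frac{dr}{r},\qquad\text{so that}\quad1\leq g\leq\Big(\frac{3L'}{|x-y_j|}\Big)^\gamma\ \text{ on }Q'.$$
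In the latter case $A=-\n\log g$ at the points of $Q'$ with $|x-y_j|\leq L'/2$. At the other points both fields are bounded by $2\gamma/L'$. In both cases, therefore, $|A+\n\log g|\leq4\gamma/L'$ on $Q'$, and
$$|\n(u/g)|\leq|Du|+|u|/L',\qquad|u/g|\leq|u|.$$
The Sobolev inequality gives $\|u/g\|_{L^{12}(Q')}\leq C(L')^{1/6}\mathcal F_{Q'}^{1/2}$. Also $\|g\|_{L^{12}(Q')}\leq C(L')^{1/6}$, since $12\gamma\leq1$. Thus
\begin{equation}\label{six}
\|u\|_{L^6(Q')}\leq C(L')^{1/3}\mathcal F_{Q'}^{1/2}.
\end{equation}
By H\"older's inequality, $\|u\|_{L^4(Q')}^2\leq CL'\mathcal F_{Q'}$. Summing over $Q'$ gives \eqref{sob}.

Next, $|A|\leq\gamma/d_1$ and the Sobolev inequality give
$$\|A\|_{L^{3/2}(Q')}\leq C\gamma(L')^{1/3},\qquad\|\varphi\|_{L^6(Q')}\leq C(L')^{-2/3}\Big(\int_{Q'}|\varphi|^2+L^2|\n\varphi|^2\Big)^{1/2}.$$
We multiply these bounds by \eqref{six} and sum over $Q'$ with the Cauchy--Schwarz inequality. This proves \eqref{dual}.

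Finally, let $w=u-P_Qu$, let $h$ solve the Neumann problem $-\Delta h=w$ in $Q$, and take $\varphi=\n h$. The cosine expansion shows that $\|\varphi\|\leq L\|w\|$ and $\|\n\varphi\|=\|w\|$, with norms in $L^2(Q)$. By \eqref{dual},
$$\|w\|^2=\int_Q(Du-Au)\cdot\overline\varphi\leq L\big(\|Du\|+C\gamma\mathcal E_Q^{1/2}\big)\|w\|.$$
It follows that
$$\|u\|^2-\|P_Qu\|^2\leq CL^2\int_Q\big(|Du|^2+\gamma^2d_2^{-2}|u|^2\big)+C\gamma^2\|u\|^2.$$
This is \eqref{poinc} once $C\gamma_0^2\leq1/2$.
\end{proof}

\subsection{A Hardy inequality with moving poles}
We return to $N$ particles. Let $A_i$, $D_i=\n_i+A_i$ and $W_i$ be the objects defined above in the variable $x_i$, with poles $x_j$ and potentials $v_{ij}$, $j\neq i$. The distances $d_1,d_2$ become $d_{i,1},d_{i,2}$.

We call $\Psi$ a \emph{test function} if it is normalized, smooth, antisymmetric in each species, and compactly supported in the set where the $x_i$ are distinct. The excluded set is a finite union of subspaces of codimension two. Hence test functions are $H^1$-dense among normalized wave functions in $H^1$.

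For free fermions, nearest neighbor inequalities go back to Lieb and Yau \cite{LiebYau}, and Hardy inequalities for triples of particles appear in \cite{HHLT}. We need an inequality of this kind for the operators $D_i$. The parameter $s$ below will be finite only in Section \ref{high}.

\begin{lema}\label{l3}
For every test function $\Psi$ and every $s\in(0,\infty]$,
\begin{equation}\label{hardy}
\sum_i\int_{\{d_{i,2}\leq s\}}\frac{|\Psi|^2}{d_{i,2}^2}\leq C\sum_i\int_{\{d_{i,2}\leq s\}}\Big(|D_i\Psi|^2+\frac{|\Psi|^2}{s^2}\Big).
\end{equation}
\end{lema}

\begin{proof}
Put $k=64q$. Let $J$ be the sum on the right of \eqref{hardy}, and let
$$I_j:=\sum_i\int_{\{d_{i,2}\leq s\}}d_{i,j}^{-2}|\Psi|^2,\qquad j\in\{2,k\}.$$
These quantities are finite. We will show that
\begin{equation}\label{two}
I_2\leq C(J+I_k)\qquad\text{and}\qquad I_k\leq C(J+\gamma^2I_2).
\end{equation}
For small $\gamma_0$, this proves the lemma.

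\smallskip
\noindent{\bf Step I: choice of the three-body weights.}
For a set $T$ of three indices let
$$c_T=\frac13\sum_{i\in T}x_i,\qquad r_T^2=\sum_{i\in T}|x_i-c_T|^2,\qquad\phi_T=r_T^{-2}.$$
Since $r_T$ is the distance to a subspace of codimension four, we have
\begin{equation}\label{harm}
\sum_{i\in T}\Delta_i\phi_T=0,\qquad\sum_{i\in T}|\n_i\log\phi_T|^2=4r_T^{-2}.
\end{equation}
The particles of $T$ are at mutual distance at most $\sqrt2\,r_T$. In particular, $d_{i,2}\leq\sqrt2\,r_T$ for $i\in T$.

Let $\lambda(y)$ be the minimum of $s$ and the radius of the smallest closed disc centered at $y$ that contains $k+1$ particles. When finite, it is $1$-Lipschitz in $y$, and also in $X$ for the norm $\max_j|x_j|$. Moreover $\lambda(x_i)=\min\{s,d_{i,k}\}$. Put
$$\eta_T=\chi\Big(\frac{3r_T}{\lambda(c_T)}\Big),\qquad Z_i=-\sum_{T\ni i}\frac{\eta_T}{k^2}\,\frac{\n_i\phi_T}{\phi_T}=\frac{2}{k^2}\sum_{T\ni i}\eta_T\,\frac{x_i-c_T}{r_T^2}.$$
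These fields are defined wherever no three particles coincide.

Call $T$ \emph{active} if $3r_T\leq\lambda(c_T)$. If $T$ is not active, then $\eta_T$ vanishes near $X$. If $T$ is active and $i\in T$, then $d_{i,k}\geq\lambda(x_i)\geq2r_T$ and $d_{i,2}\leq s$. The other two members of $T$ are then among the at most $k-1$ particles closer to $x_i$ than $d_{i,k}$. So $i$ belongs to at most $k^2/2$ active triples. Each of them contributes to $Z_i$ a term bounded by $C/r_T$, with local Lipschitz constant at most $C/r_T^2$. Consequently
\begin{equation}\label{Zbounds}
|Z_i|\leq\frac{C}{d_{i,2}}\one_{\{d_{i,2}\leq s\}},\qquad\operatorname{Lip}Z_i\leq\frac{C}{d_{i,2}^2},
\end{equation}
where $\operatorname{Lip}$ is the local Lipschitz constant at $X$ for the norm $\max_j|x_j|$.

We apply \eqref{mean} in each variable $x_i$, with $\theta_T=\eta_T/k^2$ for $T\ni i$. Then $\theta_0\geq1/2$. In the second sum of \eqref{mean} we keep only the terms containing $\theta_0$. Summing over $i$ and using \eqref{harm}, we get
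$$\sum_i\big(\dv_iZ_i-|Z_i|^2\big)\geq\frac{2}{k^2}\sum_T\frac{\eta_T}{r_T^2}-C\sum_T\sum_{i\in T}\frac{|\n_i\eta_T|}{r_T}.$$
Where $\n_i\eta_T\neq0$, the triple is active, $|\n_i\eta_T|\leq C/r_T$ and $\lambda(c_T)\leq6r_T$. The last inequality implies $\lambda(x_i)\leq7r_T$.

To estimate the main term, let $T$ consist of $i$ and its two nearest neighbors. Then $r_T^2\leq2d_{i,2}^2$. Either $\eta_T=1$, or $\lambda(x_i)\leq7r_T\leq10d_{i,2}$. In both cases
$$2\eta_Tr_T^{-2}\geq d_{i,2}^{-2}-100\lambda(x_i)^{-2}.$$
A triple arises in this way from at most three indices. We conclude that
\begin{equation}\label{Zlower}
\sum_i\big(\dv_iZ_i-|Z_i|^2\big)\geq\sum_{i:\,d_{i,2}\leq s}\Big(\frac{c}{d_{i,2}^2}-\frac{C}{d_{i,k}^2}-\frac{C}{s^2}\Big).
\end{equation}

\noindent{\bf Step II: the cross term and the first inequality in \eqref{two}.}
We claim that
\begin{equation}\label{cross}
\Big|\sum_iA_i\cdot Z_i\Big|\leq C\gamma\sum_{i:\,d_{i,2}\leq s}d_{i,2}^{-2}.
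\end{equation}
Call $\{i,j\}$ a \emph{close pair} if every other particle is at distance at least $4|x_i-x_j|$ from both $x_i$ and $x_j$. Close pairs are disjoint. If $i$ lies in no close pair, then $d_{i,2}\leq5d_{i,1}$. In that case $|A_i|\leq5\gamma/d_{i,2}$, and \eqref{Zbounds} gives the required bound for $A_i\cdot Z_i$.

Let $\{i,j\}$ be a close pair, labeled so that $d_{i,2}\leq d_{j,2}$. By \eqref{choice}, $A_j=-A_i$. The pair thus contributes $A_i\cdot(Z_i-Z_j)$, which vanishes unless $d_{i,2}\leq s$. Let $X'$ be obtained from $X$ by exchanging $x_i$ and $x_j$. The definition of $Z$ does not involve the species, so $Z_j(X)=Z_i(X')$. On the segment from $X$ to $X'$ no three particles coincide, and $d_{i,2}\geq\frac34d_{i,2}(X)$. By \eqref{Zbounds},
$$|Z_i-Z_j|\leq C|x_i-x_j|\,d_{i,2}^{-2}.$$
Since $|A_i|\leq\gamma/|x_i-x_j|$, this proves \eqref{cross}.

Integration by parts gives
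$$\int\big(|D_i\Psi|^2-|D_i\Psi+Z_i\Psi|^2\big)=\int\big(\dv_iZ_i-|Z_i|^2-2A_i\cdot Z_i\big)|\Psi|^2.$$
The integrand on the left is at most $|D_i\Psi|^2\one_{\{d_{i,2}\leq s\}}$. Summing over $i$ and using \eqref{Zlower} and \eqref{cross}, we find $(c-C\gamma)I_2\leq C(J+I_k)$. For small $\gamma_0$, this is the first inequality in \eqref{two}.

\smallskip
\noindent{\bf Step III: selection of squares.}
The remaining two steps adapt the local exclusion method of \cite{DL,LS}. Here the squares depend on the configuration.

A half-open dyadic square $Q$ is \emph{crowded} if $n(Q)>16q$. It is \emph{selected} if its side is at most $s/2$, its parent is crowded, and $4q<n(Q)\leq16q$. Selected squares are maximal among uncrowded squares, so they are disjoint. Every particle in a selected square has $d_{i,2}\leq s$. We claim that
\begin{equation}\label{select}
\sum_{i:\,d_{i,k}<s/8}d_{i,k}^{-2}\leq C\sum_{Q\text{ selected}}|Q|^{-1}.
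\end{equation}

Suppose $d_{i,k}<s/8$, and choose a dyadic number $L$ with $2d_{i,k}<L\leq4d_{i,k}$. The closed disc of radius $d_{i,k}$ about $x_i$ contains more than $64q$ particles and meets at most four dyadic squares of side $L$. One of these, say $Q$, is crowded. We assign $i$ to it and note that $d_{i,k}^{-2}\leq16|Q|^{-1}$.

An index assigned to $Q$ has $x_i\in3Q$ and $d_{i,k}\geq L/4$. A square of side $L/8$ contains at most $k$ such particles. Hence at most $24^2k$ indices are assigned to $Q$. The left side of \eqref{select} is therefore at most $C\sum|Q|^{-1}$, summed over the crowded squares of side at most $s/2$.

Each of these squares strictly contains a selected one. To find it, pass repeatedly to a child with the most particles until the square is no longer crowded. The sum of $|Q|^{-1}$ over the strict ancestors of a square $Q'$ is $\frac13|Q'|^{-1}$. This proves \eqref{select}.

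\smallskip
\noindent{\bf Step IV: the Pauli principle and the second inequality in \eqref{two}.}
Fix a dyadic square $Q$, and let $\mathcal G_Q$ be the set of configurations for which it is selected. Moving particles inside $Q$ changes neither $n(Q)$ nor the number of particles in its parent. Thus $\mathcal G_Q$ is a disjoint union of product sets $Q^S\times\mathcal Y_S$. Here $S$ is the set of indices of the particles in $Q$, and $|S|>4q$.

Freeze the variables outside $S$. Antisymmetry in each species gives
$$\sum_{i\in S}\|P_Q^{(i)}\Psi\|_{L^2(Q^S)}^2\leq q\|\Psi\|_{L^2(Q^S)}^2,$$
where $P_Q^{(i)}$ acts on $x_i$. We apply \eqref{poinc} in each variable $x_i$, $i\in S$, and add the results. Since $|S|/2-q\geq1$, integration over $\mathcal Y_S$ and summation over $S$ yield
$$\frac{1}{|Q|}\int_{\mathcal G_Q}|\Psi|^2\leq C\sum_i\int_{\mathcal G_Q\cap\{x_i\in Q\}}\big(|D_i\Psi|^2+\gamma^2d_{i,2}^{-2}|\Psi|^2\big).$$
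For fixed $i$, the sets $\mathcal G_Q\cap\{x_i\in Q\}$ are disjoint subsets of $\{d_{i,2}\leq s\}$. Summing over $Q$ and using \eqref{select}, we bound the part of $I_k$ where $d_{i,k}<s/8$ by $C(J+\gamma^2I_2)$. The remaining part is at most $64J$. This completes the proof of \eqref{two}.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
By density and Fatou's lemma, it suffices to consider a test function $\Psi$. We write
$$K:=\sum_i\|D_i\Psi\|^2,\qquad R(s):=\sum_i\int_{\{d_{i,2}\leq s\}}d_{i,2}^{-2}|\Psi|^2.$$
Lemma \ref{l3} with $s=\infty$ gives $R(\infty)\leq CK$.

\smallskip
\noindent{\bf Step I: a packing estimate.}
If $Q$ is a square of side $L$ with $n(Q)\geq3$, then
\begin{equation}\label{pack}
d_{i,2}\leq\sqrt2\,L\ \text{ for }x_i\in Q,\qquad n(Q)^2\leq CL^2\sum_{x_i\in Q}d_{i,2}^{-2}.
\end{equation}
The first bound is clear. For the second, consider the open discs of radius $d_{i,2}/2$ about the points $x_i$. No three of them have a common point. Otherwise the center $x_i$ of the largest would have two neighbors closer than $d_{i,2}$. Comparing areas gives $\sum_{x_i\in Q}d_{i,2}^2\leq CL^2$, and the Cauchy--Schwarz inequality finishes the proof of \eqref{pack}.

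\smallskip
\noindent{\bf Step II: removal of the potentials.}
We have
$$H_\eps=\sum_i\kappa_i\Big(-\Delta_i-\sum_{j\neq i}v_{ij}(x_i-x_j)\Big),$$
so we may apply \eqref{square} and Lemma \ref{l1} in each variable.

To bound the last term of that lemma, tile the plane by squares $Q$ of side $\eps$. The particles in $Q$ contribute only if $n(5Q)\geq3$, and then at most $\gamma\eps^{-2}n(5Q)^2$. By \eqref{pack} and $5\sqrt2\,\eps\leq4\ell$, the total is at most $C\gamma\sum_id_{i,2}^{-2}\one_{\{d_{i,2}\leq4\ell\}}$. Thus, under \eqref{hyp},
\begin{equation}\label{basic}
\la H_\eps\ra\geq\sum_i\kappa_i\|D_i\Psi\|^2-\gamma\sum_i\kappa_i\la W_i\ra-C\gamma R(4\ell).
\end{equation}

The function $W_i$ is at most $4\ell^{-2}$, and it vanishes unless the nearest neighbor of $x_i$ belongs to another species. In the plane, a particle is the nearest neighbor of at most six others. So $W_i\neq0$ for at most $6N_*$ particles of a most numerous species, and for at most $7N_*$ particles in all. Since $R(\infty)\leq CK$, for small $\gamma_0$ we obtain
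\begin{equation}\label{coercive}
\la H_\eps\ra\geq c\big(K+R(\infty)\big)-C\ell^{-2}N_*.
\end{equation}

\noindent{\bf Step III: the Lieb--Thirring term.}
We use a covering argument, as in \cite{Nam}. Define an absolutely continuous measure on $\rr^2$ by
$$\mu(Q):=\sum_i\int_{\{x_i\in Q\}}\big(|D_i\Psi|^2+d_{i,2}^{-2}|\Psi|^2\big).$$
For a square $Q$ of side $L$ we have
\begin{equation}\label{local}
\|\rho_\Psi\|_{L^2(Q)}\leq CL\Big(\mu(Q)+L^{-2}\int_Q\rho_\Psi\Big),\qquad\int_Q\rho_\Psi\leq2+2L^2\mu(Q).
\end{equation}
The first inequality follows from \eqref{sob} and Minkowski's inequality. The second follows from the first bound in \eqref{pack}. Letting $L\to\infty$ in \eqref{local} shows that $\mu\neq0$.

Every point of the compact support of $\rho_\Psi$ is therefore the center of a square with $L^2\mu(Q)=1$, and the sides of these squares are bounded. For such a square, \eqref{local} gives $\int_Q\rho_\Psi^2\leq CL^{-2}=C\mu(Q)$. The Besicovitch theorem provides a subcover with bounded overlap, so
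$$\int\rho_\Psi^2\leq C\mu(\rr^2)=C\big(K+R(\infty)\big).$$
We insert this in \eqref{coercive} and choose $\gamma=\gamma_0$ and $\ell=ae^{-1/\gamma_0}$. Theorem \ref{t2} follows. \hfill$\Box$

\subsection{Proof of Theorem \ref{t1}}
Resolvent convergence is preserved by a fixed bounded perturbation, and a resolvent limit of nonnegative operators is nonnegative. Hence, for the potentials \eqref{wells} and any bounded self-adjoint operator $B$,
\begin{equation}\label{limit}
H_\eps\geq B\ \text{ for all small }\eps\quad\Longrightarrow\quad H\geq B.
\end{equation}
Since $g_{\sigma\tau}(\eps)\to0$, Theorem \ref{t2} applies for small $\eps$. For real $V\in L^2\cap L^\infty(\rr^2)$ we have $\int\rho_\Psi^2\geq2\int V\rho_\Psi-\int V^2$. Therefore \eqref{limit} gives, for every $M>0$,
$$H\geq2c\sum_iV(x_i)-c\int V^2+c\sum_i\min\{d_{i,2}^{-2},M\}-Ca^{-2}N_*.$$
Given $\Psi$, we take $V=\min\{\rho_\Psi,M\}$ and let $M\to\infty$. This proves \eqref{main}. \hfill$\Box$

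\section{High densities: proof of Theorem \ref{t3}}\label{high}

By scaling we may assume that $\rho=1$ and let $a\to\infty$, with the ratios $a_{\sigma\tau}/a$ fixed.

\subsection{A preliminary operator inequality}
The following lemma plays, for attractive interactions, the role of Dyson's lemma \cite{Dy} in the form with a momentum cut-off given in \cite{LSS}.

\begin{lema}\label{l4}
For every $\delta>0$ there are $\ell>0$ and a bounded function $U\geq0$ with $\int U\leq2\pi+\delta$ such that, for large $a$ and $\gamma=1/\log(a/\ell)$,
\begin{equation}\label{dyson}
H\geq\sum_i\kappa_i\Big(\min\{|p_i|^2,8\pi\}-\gamma\max_{j:\,\sigma(j)\neq\sigma(i)}U(x_i-x_j)\Big)-\gamma\delta N.
\end{equation}
The choices of $\ell$ and $U$, and the threshold for $a$, do not depend on the particle numbers.
\end{lema}

\begin{proof}
By \eqref{limit}, it is enough to prove the inequality for $H_\eps$ under \eqref{hyp}, on a test function $\Psi$. Below, $\omega$ denotes various functions that tend to zero at zero and depend only on $q$ and the masses.

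Fix a smooth function $\zeta$ with $\min\{1,8\pi|p|^{-2}\}\leq\zeta(p)\leq1$ and $\zeta(p)=8\pi|p|^{-2}$ for large $|p|$. Put $\varphi_i=\n_i\zeta(p_i)\Psi$. Then $\|\varphi_i\|+\|\n_i\varphi_i\|\leq C$. Moreover, $\varphi_i$ is the convolution of $\Psi$, in the variable $x_i$, with a fixed kernel $G$. This kernel is $O(|x|^{-1})$ at the origin and decays rapidly, so $G\in L^1(\rr^2)$.

Expanding the square and using $2\zeta-\zeta^2\geq\zeta$, we find
\begin{equation}\label{excess}
\|D_i\Psi\|^2\geq\|D_i\Psi-\varphi_i\|^2+\la\min\{|p_i|^2,8\pi\}\ra-2\int|A_i||\Psi||\varphi_i|.
\end{equation}
Let $Y=\sum_i\|D_i\Psi-\varphi_i\|^2$. By Lemma \ref{l3},
\begin{equation}\label{apriori}
K+R(\infty)\leq C(Y+N).
\end{equation}

\noindent{\bf Step I: $\varphi_i$ is small near the poles.}
We claim that, for small $s$,
\begin{equation}\label{near}
\sum_i\int_{\{d_{i,1}\leq s\}}|\varphi_i|^2\leq\omega(s)(Y+N).
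\end{equation}
By the Cauchy--Schwarz inequality, the left side is at most $\|G\|_1\sum_i\la\xi_i\ra$, where
$$\xi_i(X):=\int_{\bigcup_{j\neq i}\{|y-x_j|\leq s\}}|G(y-x_i)|\,dy\leq\|G\|_1.$$
Tile the plane by squares $Q$ of side $L=s^{-1/4}$. If $x_i\in Q$ and $n(3Q)\leq1/s$, then
$$\xi_i\leq\int_{|y|\geq L-s}|G|+\sup_{|\mathcal O|\leq\pi s}\int_{\mathcal O}|G|=\omega(s).$$
By \eqref{pack}, the number of remaining indices is at most
$$s\sum_{Q:\,n(3Q)>1/s}n(3Q)^2\leq Cs^{1/2}\sum_id_{i,2}^{-2}.$$
Now \eqref{near} follows from \eqref{apriori}.

\smallskip
\noindent{\bf Step II: the three-body error.}
Let $\ell$ be small and $4\ell\leq s\leq\sqrt\ell$. Lemma \ref{l3} and \eqref{near} give
$$R(4\ell)\leq R(s)\leq CY+\omega(\ell)(Y+N)+Cs^{-2}\sum_i\int_{\{d_{i,2}\leq s\}}|\Psi|^2.$$
We average over this interval with respect to $ds/s$. Since $\int_d^\infty s^{-3}\,ds=1/(2d^2)$, the last term has average at most $CR(\infty)/|\log\ell|$. By \eqref{apriori},
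\begin{equation}\label{err1}
R(4\ell)\leq CY+\omega(\ell)(Y+N).
\end{equation}

\noindent{\bf Step III: the last term in \eqref{excess}.}
Let $W_i'$ equal $\ell^{-2}$ if a particle of another species lies within distance $3\ell$ of $x_i$, and zero otherwise. Freeze all variables but $x_i$, and tile the plane by squares of side $\ell$. On any square where $A_i$ does not vanish identically, we have $W_i'=\ell^{-2}$ and $d_{i,1}\leq3\ell$.

We apply \eqref{dual} on these squares, and then the Cauchy--Schwarz inequality, \eqref{apriori} and \eqref{near}. The result is
\begin{align}
\sum_i\int|A_i||\Psi||\varphi_i|&\leq C\gamma\Big(Y+N+\sum_i\la W_i'\ra\Big)^{1/2}\Big(\omega(3\ell)(Y+N)+\ell^2N\Big)^{1/2}\nonumber\\
&\leq\gamma\,\omega(\ell)\Big(Y+N+\sum_i\la W_i'\ra\Big).\label{err2}
\end{align}
Inserting \eqref{excess}, \eqref{err1} and \eqref{err2} in \eqref{basic}, we obtain
$$\la H_\eps\ra\geq(c-C\gamma)Y+\sum_i\kappa_i\big\la\min\{|p_i|^2,8\pi\}-\gamma W_i-\gamma\omega(\ell)W_i'\big\ra-\gamma\omega(\ell)N.$$
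For large $a$ the first term is nonnegative. We put $U=U_\ell+\omega(\ell)\ell^{-2}\one_{\{|x|\leq3\ell\}}$, whose integral is $2\pi+9\pi\omega(\ell)$. Taking $\ell$ small proves \eqref{dyson}.
\end{proof}

\subsection{Proof of item (i)}
Here $N=|\Omega|$ and $\rho_\sigma\leq1$. Let $0<\delta<1$, and let $\Psi$ be normalized and vanish outside $\Omega^N$. By the Pauli principle, the momentum density $\widehat n_\sigma$ of species $\sigma$ satisfies $0\leq\widehat n_\sigma\leq|\Omega|/(2\pi)^2$, as in \cite{LiYau}. Its integral is $N_\sigma$.

Let $P_\sigma$ be the projection onto momenta with $|p|^2\leq4\pi\rho_\sigma+\delta$. Let $N_\sigma^+$ be the integral of $\widehat n_\sigma$ over the remaining momenta. We subtract $4\pi\rho_\sigma$ from $\min\{|p|^2,8\pi\}$ and use the upper bound on $\widehat n_\sigma$ where the difference is negative. This gives
\begin{equation}\label{kin}
\int\min\{|p|^2,8\pi\}\,\widehat n_\sigma(p)\,dp\geq2\pi\rho_\sigma^2|\Omega|+\delta N_\sigma^+.
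\end{equation}

Next, freeze the particles that are not of species $\sigma$, and let $w(x)$ be the maximum of $U(x-x_j)$ over them. Then $\int w\leq(2\pi+\delta)(N-N_\sigma)$ and, as operators,
$$w\leq(1+\delta)P_\sigma wP_\sigma+(1+\delta^{-1})\|U\|_\infty(1-P_\sigma).$$
The trace of $P_\sigma wP_\sigma$ equals $(\rho_\sigma+\delta/(4\pi))\int w$. Using the Pauli principle again, we get
\begin{equation}\label{pot}
\sum_{i:\,\sigma(i)=\sigma}\la w(x_i)\ra\leq\big(2\pi\rho_\sigma(1-\rho_\sigma)+C\delta\big)|\Omega|+(1+\delta^{-1})\|U\|_\infty N_\sigma^+.
\end{equation}

For large $a$ we have $\gamma(1+\delta^{-1})\|U\|_\infty\leq\delta$. Then \eqref{dyson}, \eqref{kin} and \eqref{pot} yield
$$\frac{E_\Omega}{|\Omega|}\geq2\pi\sum_\sigma\kappa_\sigma\rho_\sigma^2-2\pi\gamma\sum_{\sigma<\tau}(\kappa_\sigma+\kappa_\tau)\rho_\sigma\rho_\tau-C\gamma\delta.$$
Since $\gamma\log(a^2)\to2$ and $\delta$ is arbitrary, item (i) follows.

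\subsection{Proof of item (ii)}
Put $\beta=1/\log a$, $L=\beta^{-2}$ and $\ell=\beta^9$.

\smallskip
\noindent{\bf Step I: a trial function in one box.}
Consider a square of side $L$ containing $n_\sigma=\rho_\sigma L^2+O(L)$ particles of species $\sigma$, and let $n=\sum_\sigma n_\sigma$. Let $\Phi$ be the product, over the species, of the normalized Slater determinants of the lowest Dirichlet eigenfunctions, taken to be products of sines. Counting lattice points gives
$$\sum_i\kappa_i\|\n_i\Phi\|^2=2\pi L^2\sum_\sigma\kappa_\sigma\rho_\sigma^2+O(L).$$
The eigenfunctions are bounded by $2/L$ and their gradients by $C/L$. Hence the densities $\varrho_\sigma$ of $\Phi$, extended by zero, are $C$-Lipschitz. Any two eigenfunctions $u,u'$ satisfy $\int u^2u'^2\geq L^{-2}$. It follows that
\begin{equation}\label{overlap}
\int\varrho_\sigma(x)\varrho_\tau(x+z)\,dx\geq n_\sigma n_\tau L^{-2}-C\ell L^2,\qquad|z|=\ell.
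\end{equation}

Take the potentials \eqref{wells} with $\eps<\ell$ small. For $\sigma(i)\neq\sigma(j)$, let $f_{ij}$ solve \eqref{zero} with $v=v_{ij}$, and put
$$h_{ij}=\Big(\frac{f_{ij}(|x_i-x_j|)}{f_{ij}(\ell)}-1\Big)\one_{\{|x_i-x_j|<\ell\}},\qquad F_\eps=1+\sum h_{ij}.$$
Here and below, sums without limits run over the pairs $i<j$ of different species. The function $F_\eps$ is symmetric in each species. Since $-rf_{ij}'$ is nondecreasing, we have for $|x_i-x_j|<\ell$
$$0\leq h_{ij}\leq t_{ij}\log\frac{\ell}{|x_i-x_j|},\qquad t_{ij}:=\frac{1}{\log(a_{\sigma(i)\sigma(j)}/\ell)}=\beta(1+o(1)).$$
From \eqref{zero} and $1+h_{ij}\leq F_\eps$ we obtain, in the sense of distributions,
$$H_\eps F_\eps\leq-\sum(\kappa_i+\kappa_j)\frac{t_{ij}}{\ell}\,\delta_{\{|x_i-x_j|=\ell\}},$$
where the last factor is arc length measure in the variable $x_i-x_j$. We test this against $F_\eps|\Phi|^2$ and use $F_\eps\geq1$ and \eqref{overlap}. This gives
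\begin{multline}\label{trial}
\la F_\eps\Phi,H_\eps F_\eps\Phi\ra\leq\sum_i\kappa_i\int F_\eps^2|\n_i\Phi|^2\\
-2\pi\beta L^2\Big(\sum_{\sigma<\tau}(\kappa_\sigma+\kappa_\tau)\rho_\sigma\rho_\tau+o(1)\Big).
\end{multline}

It remains to remove $F_\eps$ from the first term and from the norm. We have
$$0\leq F_\eps^2-1\leq\sum\big(2h_{ij}+n^2h_{ij}^2\big).$$
The function $|\n_m\Phi|^2$ is a product over the species. In each pair $\{i,j\}$, at least one particle is not of species $\sigma(m)$, and its marginal density is at most $4/L^2$. The integrals of $h_{ij}$ and $h_{ij}^2$ in that variable are at most $C\ell^2$. Therefore
$$\int(F_\eps^2-1)|\n_m\Phi|^2\leq Cn^4\ell^2\|\n_m\Phi\|^2,\qquad\int(F_\eps^2-1)|\Phi|^2\leq Cn^4\ell^2.$$
As $n^4\ell^2\leq C\beta^2$, the normalized function $F_\eps\Phi/\|F_\eps\Phi\|$ has energy at most $L^2\big(e(\rho_1,\ldots,\rho_q)+o(\beta)\big)$, uniformly for small $\eps$.

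\smallskip
\noindent{\bf Step II: large squares and the limit $\eps\to0$.}
We fill $\Omega$ with a grid of such boxes, separated by corridors of width $1$, and distribute each species among the boxes as evenly as possible. For large $\Omega$, each box receives $\rho_\sigma L^2+O(L)$ particles of species $\sigma$. Let $\Psi_\eps$ be the normalized antisymmetrized product of the trial functions of Step I. Different boxes do not interact, so
$$\la\Psi_\eps,H_\eps\Psi_\eps\ra\leq|\Omega|\big(e(\rho_1,\ldots,\rho_q)+o(\beta)\big).$$

By dominated convergence, $\Psi_\eps$ converges in $L^2$, as $\eps\to0$, to a normalized $\Psi$ that vanishes outside $\Omega^N$. The operators $H_\eps$ are uniformly bounded below by Theorem \ref{t2}. Hence $\min\{H_\eps,M\}\to\min\{H,M\}$ strongly for every $M$. Letting $M\to\infty$, we conclude that $\Psi$ lies in the form domain of $H$ and that
$$\la\Psi,H\Psi\ra\leq\liminf_{\eps\to0}\la\Psi_\eps,H_\eps\Psi_\eps\ra.$$
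This proves item (ii) and completes the proof of Theorem \ref{t3}. \hfill$\Box$

\section{Further comments and open questions}\label{comments}

$\bullet$ The constant $C$ in \eqref{main} contains the factor $e^{2/\gamma_0}$ and is far from optimal. For two species of equal mass, it is natural to ask whether $E(N_1,N_2)=-B_{12}\min\{N_1,N_2\}$. This would mean that no cluster larger than a pair lowers the energy. Our method does not decide this question.

$\bullet$ Theorem \ref{t3} identifies only the first correction to the free energy. The next term is expected to be of order $\rho^2/\log^2(\rho a^2)$ (see \cite{BG}), and the pairing energy is expected to be much smaller still. Both lie beyond our error estimates.

$\bullet$ The dimension enters in an essential way through \eqref{tsmall}. In the plane, $-rf'/f=1/\log(a/r)$ is small at short distances outside the range of the potential, and this allows the Hardy inequality \eqref{hardy} to absorb all error terms. In $\rr^3$ the corresponding solution behaves like $1/r$, so the same quantity tends to $1$. The argument therefore gives no information on the stability of the general $N+M$ system in three dimensions.

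\end{document}
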